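\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\om{\omega}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\bc{\beta_{\mathrm c}}
\def\dd{\,\mathrm d}
\def\from{\text{ from }}
\def\tQ{\widetilde Q}
\def\bpi{\bar\pi}

\begin{document}
\title{Diffusion and Borel type bounds for the interacting self-avoiding walk up to the theta point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Give each contact of a nearest neighbour self-avoiding walk on $\ZZ^d$ the weight $e^{\la/(2d)}$. For every $\la<1$ we show that the walk converges to Brownian motion when $d$ is large, and that its critical point has a $1/d$ expansion satisfying Borel type bounds. We also show that the Flory--Huggins free energy is exact as $d\to\infty$, so that the walk becomes dense as soon as $\la>1$.
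\end{abstract}

\section{Introduction}
A walk of length $n$ in $\ZZ^d$ is a sequence $\om_0,\dots,\om_n$ whose consecutive points are adjacent. It is self-avoiding if its points are distinct. A \emph{contact} is a pair $i<j-1$ with $\om_i$ adjacent to $\om_j$, and $J(\om)$ is the number of contacts. Put $s=1/(2d)$, fix $\la\ge0$, and define
\[
Z_n=\sum_\om e^{\la sJ(\om)},\qquad \mu=\limsup_{n\to\infty}Z_n^{1/n},\qquad \bc=1/\mu .
\]
The sum is over self-avoiding walks of length $n$ from the origin. Let $\PP_n$ be the corresponding probability measure. This is the standard lattice model of a polymer in a solvent. The polymer is predicted to be extended when the attraction is weak, and to collapse beyond a threshold called the theta point \cite{Flory,dH}.

The case $\la=0$ is well understood in high dimensions. The lace expansion of Brydges and Spencer \cite{BS} shows that the walk is diffusive \cite{Slade,HS92}. Fisher and Gaunt \cite{FG} computed the first terms of an expansion of $\mu$ in powers of $s$. Hara and Slade \cite{HS95} proved that it exists to all orders, and Graham \cite{Graham} proved that its remainders obey Borel type bounds. Formal expansions with attraction appear in \cite{NFID}.

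These proofs use repulsion: forgetting the interaction between two parts of a walk can only increase its weight. Any attraction destroys this property, as well as the inequality $Z_{m+n}\le Z_mZ_n$. Three partial results are known. Ueltschi \cite{Ueltschi} proved diffusion for $d\ge5$ and weak attraction, under a smoothness condition on the steps that forces them to have infinite range. Hammond and Helmuth \cite{HH} obtained the decay of the critical two-point function for $d\ge5$, weak attraction and sufficiently spread-out steps. Bauerschmidt, Slade and Wallace \cite{BSW} treated a four-dimensional walk in which both repulsion and attraction are weak. To our knowledge, diffusion of the nearest neighbour model was not known for any positive attraction in any dimension.

We prove it for all $\la<1$, and extend Graham's theorem to the same range.

\begin{thm}\label{Tdiff}
Let $\la_0<1$. There is a $d_0$ such that for $d\ge d_0$ and $0\le\la\le\la_0$,
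\[
Z_n\sim\kappa\mu^n,\qquad \EE_n|\om_n|^2\sim\sigma^2n\qquad(n\to\infty),
\]
with $\kappa,\sigma^2=1+O(1/d)$. Under $\PP_n$, the linearly interpolated path $(\om_{nt}/\sqrt n)_{0\le t\le1}$ converges in law to Brownian motion with variance $\sigma^2/d$ per coordinate.
\end{thm}

\begin{thm}\label{Tborel}
There are polynomials $\alpha_1=1,\alpha_2(\la),\alpha_3(\la),\dots$ with the following property. For each $\la_0<1$ there is a $C_1$ such that for all $d$ and $0\le\la\le\la_0$,
\[
\Big|\bc-\sum_{n=1}^{M-1}\alpha_n(\la)s^n\Big|\le C_1^Ms^MM!,\qquad M=1,2,\dots
\]
\end{thm}

The value $\la=1$ is a real threshold. Define the Flory--Huggins free energy
\[
\Phi(\la)=\max_{0\le\rho\le1}\Phi_\rho,\qquad
\Phi_\rho=\frac{\la\rho}2+\int_0^1\log(1-t\rho)\dd t=\frac{(\la-1)\rho}2-\sum_{k\ge2}\frac{\rho^k}{k(k+1)} .
\]
The maximiser $\rho_*$ is unique. Both $\rho_*$ and $\Phi$ vanish for $\la\le1$ and are positive for $\la>1$.

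\begin{thm}\label{Tflory}
Let $\la\ge0$ and $\eps>0$. If $d$ is large enough, then
\[
\limsup_{n\to\infty}\Big|\frac1n\log Z_n-\log(2d)-\Phi(\la)\Big|\le\eps,\qquad
\lim_{n\to\infty}\PP_n\Big(\Big|\frac{J}{dn}-\rho_*\Big|>\eps\Big)=0 .
\]
\end{thm}

So for $\la>1$ a positive fraction of the $2d$ neighbours of an average monomer is occupied, and the bound in Theorem~\ref{Tborel} fails already at $M=2$.

Two things are not proved here. Graham's conjecture that the series is Borel summable is not settled, for $\la=0$ or any other value. Also, the transition is located only in the limit $d\to\infty$. For fixed $d$ we do not show that $\mu$ has a singularity, or that the dense walk has diameter of order $n^{1/d}$.

Section~\ref{Sidea} explains the threshold and the method. In Section~\ref{Sexp} we derive the expansion, and in Section~\ref{Sdiag} we estimate its diagrams. Sections~\ref{Sdiv} and~\ref{Sboot} supply the substitute for repulsion. The last three sections prove the theorems.

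\section{The theta point and the loss of repulsion\label{Sidea}}
Let $D(x)=s$ if $|x|=1$ and $D(x)=0$ otherwise; $|x|$ is always the Euclidean norm. For $A\subset\ZZ^d$, let $\rho_A=D*1_A$. Thus $\rho_A(v)$ is the fraction of the neighbours of $v$ that lie in $A$.

A walker at $v$ gains a factor $e^{\la\rho_A(v)}$ from $A$, but loses a fraction $\rho_A(v)$ of its possible next steps. The loss is always at least as large as the gain exactly when $\la\le1$. We use this in a slightly stronger form.

\begin{lem}\label{Lstep}
Suppose that $U$ is positive on the neighbours of $v$, and that its minimum there is at least $\la$ times its maximum. Then
\[
e^{\la\rho_A(v)}\,D*(1_{A^c}U)(v)\le D*U(v).
\]
\end{lem}
\begin{proof}
With $\rho=\rho_A(v)$, we have $D*(1_AU)(v)\ge\la\rho\,D*U(v)\ge(1-e^{-\la\rho})D*U(v)$.
\end{proof}

The idea of paying for a contact with lost entropy is also behind \cite{Ueltschi,HH}. By itself the lemma controls the walk only up to fugacity $\beta=s$, which is below $\bc$. To go further we prove bounds on the walk that hold uniformly in an arbitrary attracting set $A$.

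The lace expansion turns the walk into a sequence of independent pieces with signed weights. Lemma~\ref{Lstep} deals with the pieces of length one. The longer pieces create a weak potential of unbounded range around $A$. We cancel it by lowering a test function near $A$.

Two-point functions in a variable environment were used by Brydges, Helmuth and Holmes \cite{BHH}, who bound them by monotonicity. Dividing the lace expansion kernel by the Laplacian in a Banach algebra is an idea of Bolthausen, van der Hofstad and Kozma \cite{BHK}. The recent approach to high dimensions in \cite{DMPS} avoids the lace expansion, but for walks it too rests on repulsion.

Until the end of Section~\ref{Sborel} we fix $\la_0<1$, take $0\le\la\le\la_0$, and assume that $d$ is large in terms of $\la_0$. Constants $C$ depend only on $\la_0$.

\section{The expansion in an environment\label{Sexp}}
Walks may now start anywhere. Write $|\om|$ for the length of $\om$, $\om_*$ for its endpoint, $\om^-$ for the set $\{\om_i:i<|\om|\}$, and $\circ$ for concatenation. Let $\beta=zs>0$. Put
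\[
W(\om)=\beta^{|\om|}e^{\la sJ(\om)}
\]
if $\om$ is self-avoiding, and $W(\om)=0$ otherwise. Let $\chi=\sum_nZ_n\beta^n$.

An \emph{environment} is a finite set $A$. For a walk starting outside $A$, define
\[
q_A=1_{A^c}\,e^{\la\rho_A},\qquad Q_A(\om)=\prod_{i=1}^{|\om|}q_A(\om_i),\qquad W_A=WQ_A .
\]
Since $q_Aq_B=q_{A\cup B}$ for disjoint $A$ and $B$,
\begin{equation}\label{concat}
W_A(\om\circ\om')=W_A(\om)\,W_{A\cup\om^-}(\om').
\end{equation}
As $q_A\le e$, appending a step multiplies $W_A$ by at most $e\beta$. For $|\om|\ge1$ we also need the weight without its last factor,
\[
H_A(\om)=W(\om)\prod_{0<i<|\om|}q_A(\om_i),\qquad\text{and}\qquad T_A(\om)=H_A(\om)\,(q_A(\om_*)-1).
\]
Telescoping the product $Q_B$ and using \eqref{concat} gives
\[
W_B(\om)=W(\om)+\sum_{\om=\eta\circ\om',\ |\eta|\ge1}T_B(\eta)\,W_{\eta^-}(\om').
\]
Split off the first step of a walk by \eqref{concat}, and iterate this identity. For $|\om|\ge1$ we get $W(\om)=\sum_{\om=\eta\circ\om'}\pi(\eta)W(\om')$, where
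\begin{equation}\label{pi}
\pi(\eta)=\beta\sum_{N\ge0}\ \sum_{\eta=\eta^0\circ\dots\circ\eta^N}\ \prod_{i=1}^NT_{(\eta^{i-1})^-}(\eta^i).
\end{equation}
Here $\eta^0$ is a single step, and the \emph{legs} $\eta^1,\dots,\eta^N$ have positive length. This is the lace expansion. Iterating once more,
\begin{equation}\label{renewal}
W(\om)=\sum_{m\ge1}\ \sum_{\om=\xi^1\circ\dots\circ\xi^m}\pi(\xi^1)\cdots\pi(\xi^m).
\end{equation}
We call the $\xi^i$ \emph{pieces}. A single step has $\pi=\beta$. Let $\bpi_N(\eta)$ be the sum of the absolute values of the terms of \eqref{pi} with $N$ legs, and let $\bpi=\sum_{N\ge1}\bpi_N$.

Next we choose test functions. For $p=0,\dots,9$ and $t\ge0$, let
\[
\phi_{p,t}(x)=\big(1+(t+|x|^2)/R^2\big)^{-p},\qquad \phi_p=\phi_{p,0}.
\]
The function $(R^2+t+|x|^2)^{1/2}$ is $1$-Lipschitz in $x$, so
\begin{equation}\label{lip}
\phi_{p,t}(x+w)\le\big(1+|w|/\sqrt{R^2+t}\,\big)^{2p}\phi_{p,t}(x).
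\end{equation}
Fix $R\ge4$ with $(1+2/R)^{-16}>\la_0$, and large enough for the next calculation.

Let $L_lf(x)=f(x)-\frac12f(x+e_l)-\frac12f(x-e_l)$, and put $y=R^2+t+|x|^2$. A step $\pm e_l$ changes $y$ by $1\pm2x_l$. Taylor's theorem gives
\[
L_ly^{-p}\ge p\,y^{-p-1}\big(1-C_0(1+x_l^2)/y\big)
\]
with $C_0$ absolute. Hence, for $p\le8$ and any set $I$ of at least $d-2$ coordinates,
\begin{equation}\label{super}
\sum_{l\in I}L_l\phi_{p,t}\ge\frac{p|I|}{2R^2}\,\phi_{p+1,t}.\qquad\text{In particular,}\quad \phi_p-D*\phi_p\ge\frac p{2R^2}\phi_{p+1}.
\end{equation}

Say that (H) holds at $\beta$ if $z\le2$ and, for all $A$, all $x\notin A$, all $y$ and $p=1,\dots,8$,
\begin{equation}\tag{H}
\sum_{\om\from x}W_A(\om)\,\phi_{p+1}(\om_*-y)\le50R^2\,\phi_p(x-y).
\end{equation}

\begin{lem}\label{Lstart}
{\rm(H)} holds for $z\le1$, and $\bc\ge s$.
\end{lem}
\begin{proof}
Take $y=0$. Let $W'(\om)$ be $W_A(\om)$ without the attraction factor collected at the last step, so that $W'\le W_A\le eW'$. Apply Lemma~\ref{Lstep} at $\om_*$ to the set $A\cup\om^-$. It shows that the sum of $W'\phi_p$ over the one-step extensions of $\om$ is at most $zW'(\om)\,D*\phi_p(\om_*)$. Summing over $\om$ and telescoping in the length,
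\[
\sum_{\om\from x}W'(\om)\,(\phi_p-zD*\phi_p)(\om_*)\le\phi_p(x).
\]
For $p\ge1$, use \eqref{super}. For $p=0$ we get $\chi\le e/(1-z)$.
\end{proof}

\section{Diagrammatic estimates\label{Sdiag}}
We assume (H) throughout this section. Cut a walk into $r+1$ parts in all $\binom{|\om|+r}r$ ways, and apply \eqref{concat} and (H) to the parts, last part first. For $p\ge1$ and $p+r\le8$ this gives
\begin{equation}\label{cut}
\sum_{\om\from x}(|\om|+1)^rW_A(\om)\,\phi_{p+r+1}(\om_*-y)\le C\phi_p(x-y).
\end{equation}
The last $m$ steps of a walk from $v$ to $y$ have total weight at most
\[
6^mD^{*m}(y-v)\le6^m\|D^{*m}\|_\infty(1+m^2)^9\phi_9(v-y).
\]
So for $m\ge1$ and $0\le r\le7$,
\begin{equation}\label{leg}
\sum_{\om:x\to y,\ |\om|\ge m}|\om|^rH_A(\om)\le C^m\|D^{*m}\|_\infty\,\phi_{8-r}(x-y).
\end{equation}
The steps of a closed walk can be matched in opposite pairs. Therefore $\|D^{*2j}\|_\infty=D^{*2j}(0)\le(2j-1)!!\,s^j\le(js)^j$. Also $\|D\|_\infty=s$, and $\|D^{*m}\|_\infty$ is non-increasing in $m$. It follows that $\|D^{*m}\|_\infty\le(ms)^{m/3}$ when $ms\le1$.

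\begin{lem}\label{Ldiag}
For all $A$, $v\notin A$, $N\ge1$ and $m\ge2$,
\begin{align}
\sum_{\eta\from v}\bpi_N(\eta)Q_A(\eta)\big(|\eta|^6+|\eta_*-v|^{20}\big)&\le(Cs)^N,\label{moments}\\
\sum_{\eta\from0,\ |\eta|\ge m}\bpi(\eta)&\le(Cms)^{m/6}.\label{tail}
\end{align}
\end{lem}
\begin{proof}
Let $X=\delta+2D$, where $\delta$ is the indicator of the origin. Then $|q_B-1|\le X*1_B$.

In a non-zero term of $\bpi_NQ_A$, the set $B=(\eta^{i-1})^-$ is disjoint from $A$, and $\eta^i$ starts at a point $x\notin A\cup B$. So for any $F\ge0$,
\begin{equation}\label{oneleg}
\sum_{\eta^i}|T_B(\eta^i)|Q_A(\eta^i)F(\eta^i)\le3e\,|\eta^{i-1}|\,\sup_y\sum_{\om:x\to y}H_{A\cup B}(\om)F(\om).
\end{equation}
We sum the legs in reverse order, and include the factor $|\eta^{i-1}|$ in the next application of \eqref{oneleg}.

Since $|\eta|\le\prod_{i\ge1}(1+|\eta^i|)$, the first part of \eqref{moments} follows from \eqref{leg} with $m=1$ and $r=7$.

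For the second part, let $\Delta_i$ be the distance between the ends of $\eta^i$. Then
\[
|\eta_*-v|^{20}\le(N+1)^{20}\Big(1+\sum_i\Delta_i^{20}\Big).
\]
Leg $i$ ends within distance $1$ of $(\eta^{i-1})^-$, so $\Delta_i^{20}\le\Delta_i^{14}(2|\eta^{i-1}|)^6$. Use \eqref{leg} with $r=1$ on leg $i$, noting that $|x|^{14}\phi_7(x)\le C$, and with $r=7$ on the other legs.

For \eqref{tail} we may suppose that $ms$ is small, as otherwise \eqref{moments} suffices. Let $\Lambda=(ms)^{-1/3}/C'\ge1$, and give length $j$ the submultiplicative weight $\Lambda^{\min(j,m)}$. By \eqref{oneleg} and \eqref{leg}, each leg then contributes at most $3e\sum_{j=1}^m(C\Lambda(ms)^{1/3})^j$. This is at most $1/2$ if $C'$ is large. The first step contributes at most $2\Lambda$. Thus the left side of \eqref{tail} is at most $2\Lambda^{1-m}\le2\Lambda^{-m/2}$.
\end{proof}

We must also measure how much the environment changes a piece. It is convenient to collect the attraction at the start of each step:
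\[
\tQ_A(\eta)=1\{\eta\text{ avoids }A\}\exp\Big(\la\sum_{t<|\eta|}\rho_A(\eta_t)\Big).
\]
This is multiplicative under concatenation. For walks starting outside $A$ it is within a factor $e$ of $Q_A$. Call a function \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates.

\begin{lem}\label{Lsens}
There are a constant $C_2$ and a symmetric $k\ge0$, with $\sum_wk(w)(1+|w|)^4\le Cs^2$, such that the following holds. For all $A$ and $v\notin A$ there are numbers $b(\eta,u)\ge0$, vanishing unless $u$ is within distance $1$ of a vertex of $\eta$, with
\[
\bpi(\eta)\,|\tQ_A(\eta)-1|\le\sum_{u\in A}b(\eta,u),\qquad
\sum_{\eta\from v}b(\eta,u)\le\Big(k+C_2s\sum_{t=0}^5D^{*t}\Big)(u-v).
\]
\end{lem}
\begin{proof}
Take $v=0$. Let $Q_A^t(\eta)=1\{\eta\text{ avoids }A\}\prod_{t'>t}q_A(\eta_{t'})$. Telescoping only the attraction shows that the first inequality holds with
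\[
b(\eta,u)=\bpi(\eta)\Big[1\{\eta_*=u\}+\sum_{t<|\eta|}\big(1\{\eta_t=u\}+2D(\eta_t-u)Q^t_A(\eta)\big)\Big].
\]
Consider the term $1\{\eta_*=u\}$. A piece with one leg ends within distance $1$ of the origin, so such pieces contribute at most $Cs(\delta+D)(u)$. The other pieces go into $k$, by \eqref{moments}.

It remains to bound
\[
\sum_\eta\bpi(\eta)\sum_{t<|\eta|}1\{\eta_t=x\}Q_A^t(\eta),
\]
uniformly in $A$ (including $A=\emptyset$), by $(k_0+Cs\sum_{t\le4}D^{*t})(x)$, with $k_0$ symmetric and of fourth moment $O(s^2)$. Convolving with $X$ then finishes the proof.

The term $t=0$ is at most $Cs\,\delta(x)$. Otherwise $\eta_t$ cuts some leg as $\eta^i=\om\circ\om'$ with $|\om'|\ge1$. Put $B=(\eta^{i-1})^-$.

Suppose first that $N=1$ and $|\om'|\le3$. The sum over $\om'$ is at most $C\sum_{j=1}^3D^{*j}*X(x)$. The sum over $\eta^0\circ\om$, a walk of positive length from $0$ to $x$, is at most $Cs$ by \eqref{leg}. This gives a bound of the required form.

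In the other cases, sum the legs after $\eta^i$ by \eqref{oneleg}. If there are any, they contribute at most $Cs(|\om|+1)|\om'|$. The whole piece avoids $A$, so $\om'$ is weighted by the environment $A\cup B\cup\om^-$, a disjoint union. By \eqref{leg}, the sum over $\om'$ with the factor $|\om'|$ is at most
\[
Cs\sum_{u'\in B}\phi_7(x-u').
\]
Here $s$ can be replaced by $s^2$ if $|\om'|\ge4$.

What is left depends on $A$ only through the avoidance indicator, which we drop. The result is a symmetric function of $x$, which we take as $k_0$. To find its fourth moment, let $\eta'=\eta^0\circ\dots\circ\eta^{i-1}$ and use
\[
(1+|x|)^4\phi_7(x-u')\le C|\eta'|^4\phi_5(x-u').
\]
By \eqref{cut}, $\sum_\om(|\om|+1)W_B(\om)\phi_5(\om_*-u')\le C$. There are at most $|\eta'|$ choices of $u'$. By \eqref{moments}, the sum over $\eta'$ with the factor $|\eta'|^5$ is at most $C$, and at most $Cs$ if $i\ge2$.

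So $\om'$ always supplies one factor $s$. A second comes from an earlier leg, from a later leg, or from $|\om'|\ge4$.
\end{proof}

\section{Dividing by the Laplacian\label{Sdiv}}
Let $S_w$ be the uniform distribution on the images of $w$ under permutations and sign changes.

\begin{lem}\label{Ldiv}
For each $w$ there is an $E_w\in\ell^1(\ZZ^d)$ with $\delta-S_w=(\delta-D)*E_w$ and the following property. Let $0\le p\le8$. If $0\le F(x+w')\le\phi_p(x)$ for all $x$ and all $|w'|\le|w|$, then
\[
|E_w|*F\le Cd\,|w|^4\phi_p .
\]
We can take $E_0=0$, and $E_w=\delta$ when $|w|=1$.
\end{lem}
\begin{proof}
The last sentence is clear. The operator $L_l$ has Fourier multiplier $\hat L_l=1-\cos\theta_l$, and $1-\hat D=d^{-1}\sum_l\hat L_l$.

Consider non-negative functions $\nu$ that are even in each coordinate and supported in the box $\{x:|x_l|\le|w_l|\text{ for all }l\}$. Telescope the product $\prod_l\cos(x_l\theta_l)$, and use Fej\'er's identity
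\[
1-\cos m\theta=(1-\cos\theta)\sum_{|j|<|m|}(|m|-|j|)e^{ij\theta}.
\]
This gives $\hat\nu(0)-\hat\nu=\sum_l\hat L_l\hat\nu_l$, where $\nu_l$ is a function of the same kind with mass $\sum_x\nu(x)x_l^2$.

Apply this to the uniform distribution on the sign changes of $w$, and then to each $\nu_l$. After averaging over permutations,
\[
1-\hat S_w=|w|^2(1-\hat D)-\sum_{i,j}\hat L_i\hat L_j\hat\nu_{ij}.
\]
The $\nu_{ij}$ are non-negative, are supported in $\{|x|\le|w|\}$, and have total mass at most $|w|^4$. So we take $E_w=|w|^2\delta-\sum_{i,j}\nu_{ij}*g_{ij}$, where
\[
\hat g_{ij}=d\int_0^\infty\hat L_i\hat L_j\prod_le^{-t\hat L_l}\dd t .
\]
It suffices to show that $|g_{ij}|*\phi_p\le Cd\,\phi_p$.

Let $I$ be the set of coordinates other than $i$ and $j$. Since $\partial_t\phi_{p,t}=-pR^{-2}\phi_{p+1,t}$, the maximum principle and \eqref{super} give
\[
\exp\Big(-t\sum_{l\in I}L_l\Big)\phi_p\le\phi_{p,t}.
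\]
The remaining factor is, up to a constant and a shift, a convolution of four first differences $\nabla h_{t'}$, with $t'=t/2$ or $t/4$. Here $h_t(x)=e^{-t}I_x(t)$ is the one-dimensional heat kernel. For $x\ge0$,
\[
0\le h_t(x)-h_t(x+1)\le h_t(x)-h_t(x+2)=2(x+1)h_t(x+1)/t .
\]
Use this for $t\ge1$, and the triangle inequality for $t<1$. We obtain
\[
\sum_x|\nabla h_{t'}(x)|\big(1+|x|/\sqrt{1+t}\big)^{16}\le C(1+t)^{-1/2}.
\]
By \eqref{lip}, $|g_{ij}|*\phi_p\le Cd\int_0^\infty(1+t)^{-2}\phi_{p,t}\dd t\le Cd\,\phi_p$.
\end{proof}

\section{Bounds that are uniform in the environment\label{Sboot}}
\begin{lem}\label{Lboot}
Suppose that {\rm(H)} holds, $z\ge1$ and $\chi<\infty$. Then $z\le1+Cs$, and {\rm(H)} holds with $22R^2$ in place of $50R^2$. Moreover, $\sum_{\om\from x}W_A(\om)\le11\chi$ for all $A$ and $x\notin A$.
\end{lem}
\begin{proof}
Let $\Pi(x)$ be the sum of $\pi(\eta)$ over pieces from $0$ to $x$ of length at least $2$. Let $K=\delta-zD-\Pi$. By \eqref{renewal},
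\begin{equation}\label{chi}
1/\chi=1-z-\sum_x\Pi(x),
\end{equation}
so $z\le1+Cs$ by \eqref{moments}. As $\Pi$ is symmetric,
\[
K=\chi^{-1}\delta+(\delta-D)*Y,\qquad Y=z\delta+\sum_w\Pi(w)E_w .
\]
Fix $A$ and $p\in\{0,\dots,8\}$. Take $y=0$, and write $\phi=\phi_p$.

Only pieces with at least two legs contribute to $\Pi(w)$ when $|w|>1$. So \eqref{lip}, \eqref{moments} and Lemma~\ref{Ldiv} give
\[
|Y-\delta|*\phi\le\Big(Cs+Cd\sum_{|w|>1}|\Pi(w)|(1+|w|)^{20}\Big)\phi\le Cs\,\phi .
\]
Thus $Y$ has a convolution inverse, with $|Y^{-1}-\delta|*\phi\le Cs\,\phi$.

For $p\ge1$ let $F_w(u)=1_A(u)\phi(u)1\{|u|\ge2|w|\}$. For $p=0$ let $F_w=1_A$. In both cases $F_w(x+w')\le C\phi(x)$ whenever $|w'|\le|w|$. With $k$ and $C_2$ from Lemma~\ref{Lsens}, define the test function
\[
U=Y^{-1}*\Big[\phi-2^{17}\Big(C_2s\sum_{t=1}^5\sum_{l=0}^{t-1}D^{*l}*F_0+\sum_wk(w)E_w*F_w\Big)\Big].
\]
By Lemmas~\ref{Lsens} and~\ref{Ldiv}, $|U-\phi|\le Cs\,\phi$. Every $F_w$ vanishes outside $A$. So for $v\notin A$,
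\begin{equation}\label{KU}
K*U(v)=\chi^{-1}U(v)+(\phi-D*\phi)(v)+2^{17}\Gamma(v),
\end{equation}
where
\[
\Gamma(v)=C_2s\sum_{t=1}^5D^{*t}*F_0(v)+\sum_wk(w)F_w(v+w).
\]
We want a lower bound, for $v\notin A$, on
\begin{align*}
\Psi(v)&=U(v)-\sum_{\eta\from v}\pi(\eta)\tQ_A(\eta)U(\eta_*)\\
&=K*U(v)+\sum_{\eta\from v}\pi(\eta)\big(1-\tQ_A(\eta)\big)U(\eta_*).
\end{align*}
We divide the pieces in the last sum into three groups.

(i) \emph{Single steps.} By the choice of $R$ and the bound $|U-\phi|\le Cs\phi$, Lemma~\ref{Lstep} applies to $U$. These pieces therefore make a non-negative contribution.

(ii) \emph{Pieces with $2\le|\eta|\le|v|/10$.} When $p=0$ we put all pieces of length at least $2$ in this group. Suppose that $u\in A$ and $b(\eta,u)>0$. If $p\ge1$ then $|u-v|\le|v|/5$, so $|u|\ge2|u-v|$ and $|\eta_*|\ge|u|/2$. Hence, for every $p$,
\[
U(\eta_*)\le2\phi(\eta_*)\le2^{17}F_{u-v}(u)\le 2^{17}F_0(u).
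\]
By Lemma~\ref{Lsens}, this group contributes at most $2^{17}\Gamma(v)$ in absolute value. It is cancelled by the last term of \eqref{KU}.

(iii) \emph{The remaining pieces.} These have $|\eta|>|v|/10$. If $|\eta_*-v|\le|v|/2$, then $\phi(\eta_*)\le C\phi(v)\le C|\eta|^2\phi_{p+1}(v)$. Otherwise $\phi(\eta_*)\le1\le C(1+|\eta_*-v|)^{18}\phi_{p+1}(v)$. Apply \eqref{moments} to $A$ and to the empty set. This group contributes at most $Cs\,\phi_{p+1}(v)$ in absolute value.

With \eqref{super} we conclude that, outside $A$,
\[
\Psi\ge\phi_{p+1}/(4R^2)\quad(p\ge1),\qquad\qquad\Psi\ge1/(2\chi)\quad(p=0).
\]
Now split off the last piece in \eqref{renewal}, multiply by $\tQ_A(\om)U(\om_*)$, and sum over $\om$. This gives
\[
\sum_{\om\from x}W(\om)\tQ_A(\om)\Psi(\om_*)=U(x)\le2\phi(x).
\]
The sums converge absolutely, because $\chi<\infty$ and $\tQ_A\le e^{|A|}$ on self-avoiding walks. Since $Q_A\le e\tQ_A$, the lemma follows.
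\end{proof}

\begin{cor}\label{Ccrit}
At $\beta=\bc$, {\rm(H)} holds and $\sum_{\eta\from0}\pi(\eta)=1$.
\end{cor}
\begin{proof}
Suppose that Lemma~\ref{Lboot} applies at $\beta$. Cutting walks as in \eqref{cut} gives $\sum_\om\binom{|\om|+r}rW_A(\om)\le(11\chi)^{r+1}$ for all $r$. So $|\om|$ has an exponential moment under $W_A$, uniformly in $A$ and the starting point. In particular $\beta<\bc$. Also
\[
\phi_{p+1}(\om_*-y)\le(1+|\om|)^{16}\phi_p(x-y).
\]
Hence a small increase in $\beta$ raises the left side of (H) by at most $\phi_p(x-y)$, and (H) continues to hold.

By monotone convergence and Lemma~\ref{Lstart}, (H) holds on an interval $(0,\beta^*]$ with $\beta^*\ge s$. If $\beta^*<\bc$, the previous paragraph applies at $\beta^*$, which is a contradiction. So (H) holds at $\bc$. The same paragraph shows that $\chi(\bc)=\infty$. Let $\beta\uparrow\bc$ in \eqref{chi}, using \eqref{moments} for domination.
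\end{proof}

\section{Proof of Theorem~\ref{Tdiff}}
From here the argument follows the pattern of the case $\la=0$ \cite{Slade}. Take $\beta=\bc$. For walks from the origin, let
\[
c_n(\theta)=\sum_{|\om|=n}W(\om)e^{i\theta\cdot\om_*},\qquad \pi_j(\theta)=\sum_{|\eta|=j}\pi(\eta)e^{i\theta\cdot\eta_*}.
\]
By \eqref{renewal}, $\sum_nc_n(\theta)\zeta^n=(1-\sum_j\pi_j(\theta)\zeta^j)^{-1}$. By Corollary~\ref{Ccrit},
\[
1-\sum_j\pi_j(0)\zeta^j=(1-\zeta)y(\zeta),\qquad y(\zeta)=\sum_j\pi_j(0)(1+\zeta+\dots+\zeta^{j-1}).
\]
Let $\Sigma(\zeta)=\sum_\eta\pi(\eta)|\eta_*|^2\zeta^{|\eta|}$. We work in the Banach algebra $\mathcal W$ of power series with absolutely summable coefficients. By \eqref{moments}, $\|y-1\|\le Cs$ and $\|\Sigma-\zeta\|\le Cs$, so $1/y\in\mathcal W$. Put $\kappa=1/y(1)$ and $\sigma^2=\kappa\Sigma(1)$.

If $f_n\to f$ in $\mathcal W$ and $n'/n\to t>0$, then
\[
n^{-m}[\zeta^{n'}](1-\zeta)^{-m-1}f_n\to t^mf(1)/m!,
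\]
and the coefficient itself is bounded by $\binom{n'+m}m\|f_n\|$. Hence $Z_n\bc^n=c_n(0)\to\kappa$.

Odd derivatives of $\pi_j$ vanish at $\theta=0$. So the second moment has generating function $\Sigma/((1-\zeta)y)^2$, which gives $\EE_n|\om_n|^2\sim\sigma^2n$. The fourth moment has a generating function of the form $(1-\zeta)^{-3}f$ with $f\in\mathcal W$, so it is $O(n^2)$.

Let $\Delta_n(\zeta)=\sum_j(\pi_j(0)-\pi_j(\theta/\sqrt n))\zeta^j$. Then $n\Delta_n\to|\theta|^2\Sigma/(2d)$ in $\mathcal W$. By dominated convergence in $m$,
\begin{equation}\label{clt}
c_{n'}(\theta/\sqrt n)=\sum_{m\ge0}[\zeta^{n'}]\frac{(-\Delta_n)^m}{((1-\zeta)y)^{m+1}}\longrightarrow\kappa\,e^{-t\sigma^2|\theta|^2/(2d)} .
\end{equation}

Now fix $0<t_1<\dots<t_l<1$. In \eqref{renewal}, single out the piece that contains step number $\lceil nt_i\rceil$, for each $i$. A piece of length $j$ can contain a given step in $j$ ways, and $\sum_jj\pi_j(0)=1/\kappa$. The $l+1$ stretches before, between and after these pieces resum to independent factors $c_{n'}(\cdot)$, which are uniformly bounded.

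By \eqref{moments}, long marked pieces are negligible. This includes any piece containing two marked steps. So \eqref{clt} shows that the joint characteristic function of the increments tends to $\kappa^{-1}\kappa^{l+1}\kappa^{-l}=1$ times the Brownian one.

Finally, apply the same decomposition at two times $i<j$. The fourth moment bound and $\sum_\eta|\pi(\eta)||\eta|^5<\infty$ give $\EE_n|\om_j-\om_i|^4=O((j-i)^2)$, uniformly in $n$. This proves tightness.\qed

\section{Proof of Theorem~\ref{Tborel}\label{Sborel}}
As in \cite{Graham}, we group walks by the number of axes they use. Call a walk \emph{canonical} if it first uses the axes in the order $1,2,\dots$, each in the positive direction. If $\om$ uses $t(\om)$ axes, then
\[
s^jZ_j=\sum_{\om\text{ canonical},\ |\om|=j}s^{j-t(\om)}e^{\la sJ(\om)}\prod_{i<t(\om)}(1-2is),
\]
the sum being over self-avoiding walks. This is an entire function of $s$.

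Suppose that $|s|\le1/j$. At each step there are at most $2j$ choices along old axes, each of weight $|s|$, and one choice along a new axis, of weight at most $3$. Also $J\le j^2$. So $|s^jZ_j|\le(5e)^j$.

Define entire functions $P_j$ by
\[
\sum_{j\ge0}s^jZ_jz^j=\Big(1-\sum_{j\ge1}P_j(s)z^j\Big)^{-1}.
\]
Then $P_1=1$, and $|P_j(s)|\le C^j$ for $|s|\le1/j$. When $s=1/(2d)$, the number $P_j(s)z^j$ is the total weight of the pieces of length $j$.

For $j\ge2$, \eqref{tail} at $z=1$ shows that $P_j$ vanishes at $0$ to order at least $j/6$. By the Schwarz lemma,
\[
|P_j(s)|\le C^j(j|s|)^{j/6},\qquad |s|\le1/j .
\]
Given $M\ge1$, let
\[
f_M(z,s)=1-z-\sum_{j=2}^{6M-1}P_j(s)z^j.
\]
There is an $\eps_0>0$ such that the sum is at most $1/10$ in modulus whenever $|z|\le3$ and $|s|\le\eps_0/M$. By Rouch\'e's theorem, $f_M(\cdot,s)$ has a unique zero $z_M(s)$ in $|z|<2$, and $z_M$ is analytic in $s$. By Cauchy's estimate, $|z-z_M(s)|\le2|f_M(z,s)|$ for $|z|\le2$.

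Decrease $\eps_0$ so that $s\le\eps_0$ makes $d$ large enough for the previous sections. Put $z_{\mathrm c}=\bc/s$. Since $\mu\ge d$, we have $z_{\mathrm c}\le2$ for every $d$. Corollary~\ref{Ccrit} and \eqref{tail} give
\[
|z_{\mathrm c}-z_M(s)|\le2|f_M(z_{\mathrm c},s)|\le(CMs)^M .
\]
The Taylor coefficients $a_n$ of $z_M$ satisfy $|a_n|\le2(M/\eps_0)^n$. Therefore, when $Ms\le\eps_0/2$,
\begin{equation}\label{final}
\Big|z_{\mathrm c}-\sum_{n<M}a_ns^n\Big|\le(CMs)^M .
\end{equation}
Letting $d\to\infty$ shows that $a_n$ does not depend on $M$ once $M>n$. Expanding the equation $f_M=0$ in powers of $s$ shows that $a_0=1$ and that $a_n$ is a polynomial in $\la$.

When $Ms>\eps_0/2$, \eqref{final} holds with a larger $C$, by the bounds on $z_{\mathrm c}$ and $a_n$. Put $\alpha_{n+1}=a_n$, multiply by $s$, and use $M^M\le e^MM!$.\qed

\section{Proof of Theorem~\ref{Tflory}}
Now $\la\ge0$ is arbitrary and fixed, and $o(1)$ refers to $d\to\infty$. It is enough to prove the statement about $Z_n$. Indeed, $\EE_ne^{tsJ}=Z_n(\la+t)/Z_n(\la)$ and $\Phi'(\la)=\rho_*/2$, so the statement about $J$ follows from Chernoff's bound.

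\medskip\noindent\emph{Upper bound.} We adapt Radhakrishnan's entropy proof of Br\'egman's theorem \cite{Rad}. We have $\log Z_n=\mathrm{Ent}(\om)+\la s\,\EE_nJ$, where $\mathrm{Ent}$ is the entropy under $\PP_n$.

Divide the vertices of $\om$ into consecutive segments of $\ell=d^2$ points; the last may be shorter. Let $2dr_i$ be the number of neighbours of $\om_i$ that lie in other segments.

A set of $\ell$ lattice points spans at most $\ell\log_2\ell$ edges. To see this, split it by a hyperplane and use induction, since the number of edges that cross is at most the size of the smaller part. Hence
\[
\la sJ\le\frac\la2\sum_ir_i+o(1)n .
\]
First reveal the initial point of every segment. This has entropy at most $(n/\ell)\,d\log(2\ell+1)=o(1)n$. Then give the segments independent uniform times in $[0,1]$, and reveal them in that order, one step at a time.

The step out of $\om_i$ has at most $2d-N_i$ possible values, where $N_i$ counts the neighbours of $\om_i$ in segments with earlier times. Given $\om$ and the time $t$ of the segment of $\om_i$, the mean of $N_i$ is $2d\,tr_i$. By the chain rule and Jensen's inequality,
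\[
\mathrm{Ent}(\om)\le o(1)n+\sum_i\EE_n\Big[\log(2d)+\int_0^1\log(1-tr_i)\dd t\Big].
\]
The terms for the last points of segments are not needed, but they are positive. Adding the two bounds gives $\log Z_n\le n(\log(2d)+\Phi(\la)+o(1))$.

\medskip\noindent\emph{Lower bound.} We cover a random set by short paths, and join them using two spare dimensions. The paths are counted by the following lemma.

\begin{lem}\label{Lmatch}
Consider a bipartite graph with $N$ vertices, and a set of $m$ of its edges with maximum degree at most $\Delta$. For $0<w\le1$,
\[
\log\sum_{\text{\rm matchings}}w^{\#\text{\rm unmatched vertices}}\ge\frac m\Delta\log\Delta+\Big(N-\frac{2m}\Delta\Big)\log w-\frac N2 .
\]
\end{lem}
\begin{proof}
The Egorychev--Falikman theorem \cite{Ego,Fal} says that a doubly stochastic $N\times N$ matrix has permanent at least $N!/N^N\ge e^{-N}$. Any positive matrix $G$ can be scaled to a doubly stochastic one by positive diagonal matrices (see \cite{LSW}). By positivity of relative entropy, every doubly stochastic $P$ therefore satisfies
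\[
\log\operatorname{per}G\ge\sum_{i,j}P_{ij}\log(G_{ij}/P_{ij})-N.
\]
This extends to non-negative $G$ by continuity.

Let $G$ be the adjacency matrix plus $w^2$ times the identity. As the graph is bipartite, $\operatorname{per}G$ is at most the square of the sum in the lemma. Let $P$ equal $1/\Delta$ on the chosen edges, with the remaining mass on the diagonal.
\end{proof}

Fix $0<\rho<1$ and $\eps>0$, and let $\beta=se^{\eps-\Phi_\rho}$. We show that $\liminf Z_n^{1/n}\ge1/\beta$ for large $d$. Put $r=\lceil\log^2d\rceil$ and $\ell=r^2$, and take $L\ge d$. Write lattice points as $(x,y,h,h')$ with $y\in\ZZ^{d-3}$, and let
\[
B=\{1,\dots,r\}\times\{1,\dots,L\}^{d-3}\times\{0\}\times\{0\}.
\]
A \emph{configuration} gives each point of $B$ a label in $\{0,\dots,\ell\}$, and chooses a matching between the points labelled $j$ and $j+1$, for each $1\le j<\ell$. Let $V$ be the set of points with non-zero label, and let $e(V)$ be the number of lattice edges it spans. The matchings partition $V$ into paths. Let $\mathcal N$ be the number of paths.

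\smallskip\emph{Joining the paths.} A \emph{row} is the set of points with a given $y$. Order the $m=|B|/r$ rows that meet $B$ along a snake $y^1,\dots,y^m$ running from the face $y_1=1$ to the face $y_1=L$. Add the outward neighbours $y^0$ and $y^{m+1}$ at its two ends.

Join row $y^i$ to row $y^{i+1}$ by one or two \emph{links}. These are lattice edges at $h=h'=0$, with $x\in\{-1,-2\}$ for even $i$ and $x\in\{-3,-4\}$ for odd $i$. Use one link for $i=0$. Choose the later numbers so that each of $y^1,\dots,y^m$ contains an even number of ends of paths and links, a one-point path having two ends. By parity there is one link for $i=m$.

The multigraph whose vertices are rows, and whose edges are paths and links, has an Euler trail from $y^0$ to $y^{m+1}$. The trail pairs up the ends in each row. Number the pairs in a row, starting with those that consist of two link ends.

Connect the $t$-th pair at height $h=t$, as follows. A link end, or the first end of a path, climbs in the $h$ direction at $h'=0$. The last end of a path moves to $h'=2$ and then climbs. At height $t$ both ends step to $h'=1$, where they are joined in the $x$ direction.

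These connections are disjoint. Each has length $O(r)$, and length $O(1)$ if it joins two links. We obtain a self-avoiding walk of length at most $|V|+C(r\mathcal N+m)$, with $J\ge e(V)-|V|$. The walk determines the paths, and so determines the configuration up to $(2\ell)^{\mathcal N}$ choices. With $w=\beta^{Cr}/(2\ell)$, the total weight $\Xi$ of these walks satisfies
\[
\Xi\ge e^{-o(1)|B|}\sum_{\text{configurations}}\beta^{|V|}e^{\la s\,e(V)}w^{\mathcal N}.
\]

\emph{Counting.} Choose the labels independently, each non-zero label having probability $\rho/\ell$. By Jensen's inequality, the logarithm of the last sum is at least the entropy of the labels plus the expected logarithm of the sum over matchings.

Apply Lemma~\ref{Lmatch} to each pair of consecutive labels, with $\Delta=(1+d^{-1/3})2d\rho/\ell$. Choose the edges whose endpoints both have degree at most $\Delta$. By Chebyshev's inequality, an edge is left out with probability $O(d^{-1/4})$. So the total number of chosen edges has mean $\Delta\rho|B|(1-O(1/\ell))$.

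The lowest point of each path either has label $1$ or is unmatched with the label below. Since $\log(1/w)=o(\ell)$ and $\log d=o(\ell)$, it follows that
\[
\EE\log\sum_{\text{matchings}}w^{\mathcal N}\ge|B|\big(\rho\log(2d\rho/\ell)-\rho-o(1)\big).
\]
The labels have entropy $-|B|\big((1-\rho)\log(1-\rho)+\rho\log(\rho/\ell)\big)$. Also $\EE|V|=\rho|B|$ and $\la s\,\EE e(V)=|B|(\la\rho^2/2-o(1))$. Adding these,
\begin{align*}
\frac{\log\Xi}{|B|}&\ge\rho\log(2d\beta)+\frac{\la\rho^2}2-\rho-(1-\rho)\log(1-\rho)-o(1)\\
&=\rho\big(\log(2d\beta)+\Phi_\rho\big)-o(1)=\rho\eps-o(1),
\end{align*}
uniformly in $L\ge d$.

Fix $d$ large and let $L\to\infty$. The walks have only $O(r|B|)$ possible lengths, so those of some length $n_0$ have total weight at least $1$. Each starts at $y_1=0$, ends at $y_1=L+1$, and lies strictly between these values otherwise. Translates of them can therefore be concatenated freely without losing contacts. Padding with fewer than $n_0$ straight steps gives $Z_n\beta^n\ge\beta^{n_0}$ for every $n$.

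Hence $\liminf n^{-1}\log Z_n\ge\log(2d)+\Phi_\rho-\eps$. As $\Phi(\la)$ is the supremum of $\Phi_\rho$ over $0<\rho<1$, Theorem~\ref{Tflory} follows.\qed

\end{document}
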